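\documentclass{article}
\usepackage[margin=1.1in,letterpaper]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\Mc}{\mathcal{M}}
\newcommand{\Yc}{\mathcal{Y}}
\newcommand{\reals}{\mathbb{R}}
\newcommand{\pd}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ip}[2]{\langle #1,\, #2\rangle}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\frob}[1]{\|#1\|_{\mathrm F}}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\grad}{grad}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\trace}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{rmk}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Markov Type of Symmetric Spaces via Triangular Coordinates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how fast a reversible Markov chain can travel in a symmetric space of noncompact type, as measured by Ball's Markov type~2 constant. We show that this constant is governed by the rank and not by the dimension: if $r$ is the largest rank of an irreducible factor, it lies between $c\sqrt r$ and $C\sqrt{r\log(r+1)}$, for universal constants $c,C>0$. In particular, it is $n^{1/2+o(1)}$ for the manifold of $n\times n$ positive definite matrices, and the infinite-dimensional version of this manifold has no nontrivial Markov type. We give two applications to Lipschitz extension: (i) maps from a subset of a symmetric space into any Hadamard space extend with loss $O(\sqrt{r\log(r+1)})$; and (ii) for maps from positive definite matrices to Hilbert space, the loss is unbounded as $n\to\infty$.
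\end{abstract}

\section{Introduction}
We are interested in the best constant $M$ in the inequality
\begin{equation}\label{eq:type}
 \E\, d\bigl(f(Z_0),f(Z_t)\bigr)^p\ \le\ M^p\, t\ \E\, d\bigl(f(Z_0),f(Z_1)\bigr)^p ,
\end{equation}
where $(Z_s)$ is any stationary reversible Markov chain on a finite set $\Omega$, $f$ is any map from $\Omega$ to a metric space $\Mc$, and $t\ge1$ is any integer. This constant is denoted $M_p(\Mc)$, and $\Mc$ has \emph{Markov type $p$} if it is finite. Ball~\cite{ball} introduced the notion because $M_2(\Mc)$ controls the extension of Lipschitz maps defined on subsets of $\Mc$.

Hilbert space has $M_2=1$~\cite{ball}. Every Alexandrov space of nonnegative curvature, and so every symmetric space of compact type, has $M_2\le1+\sqrt2$~\cite{ohta}. Nonpositive curvature is less well understood. Naor, Peres, Schramm and Sheffield~\cite{npss} treated trees and pinched negatively curved manifolds, and asked whether all CAT(0) spaces have Markov type~2. Singular counterexamples come from the work of Gromov~\cite{gromov} and Kondo~\cite{kondo}. On the other hand, each individual symmetric space of noncompact type does have Markov type~2, by a theorem of Ding, Lee and Peres~\cite{dlp}.

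This leaves the quantitative question for symmetric spaces: is the constant universal, as in the compact case, and if not, how does it grow? To our knowledge this has not been decided even for the manifold $\pd_n$ of positive definite matrices, which contains a rescaled copy of every irreducible symmetric space of noncompact type once $n$ is large. We show that
\begin{equation}\label{eq:main}
 c\sqrt r\ \le\ M_2(\Mc)\ \le\ C\sqrt{r\log(r+1)} ,
\end{equation}
where $r$ is the largest rank of an irreducible factor of $\Mc$. Thus the constant is not universal, and its order of growth is determined up to a factor $\sqrt{\log(r+1)}$.

\vskip10pt
\noindent\textbf{Summary of results}. We prove the following.
\begin{enumerate}
\item A symmetric subspace of $\pd_n$ in which at most $q$ eigenvalues can vary has $M_2\le C\sqrt{q\log(q+1)}$, whatever $n$ is (Theorem~\ref{thm:upper}). We control the small eigenvalues of the displacement by a curvature estimate, and the large ones by the oscillation of $q$ scalar functions along the chain.
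\item We have $M_p(\pd_n)\ge\frac1{12}\lfloor n/2\rfloor^{1-1/p}$ (Theorem~\ref{thm:lower}). The proof uses an explicit \emph{solvable} group whose orbit in $\pd_n$ imitates the free group up to radius $n/2$. Together with the upper bound, this gives~\eqref{eq:main} (Theorem~\ref{thm:rank}).
\item Lipschitz maps from subsets of $\Mc$ to Hadamard spaces extend with a loss that depends only on $r$ (Theorem~\ref{thm:ext}). This dependence cannot be removed, even for maps from $\pd_n$ to Hilbert space (Theorem~\ref{thm:noext}).
\end{enumerate}

\noindent\textbf{Related work}. The finiteness result of~\cite{dlp} passes through the Nagata dimension~\cite{ls} and random partitions. The bounds obtained this way deteriorate with the dimension, as do those of~\cite{npss} for pinched manifolds. By contrast, \eqref{eq:main} gives one bound for all spaces of a given rank.

Our proofs combine several known ideas. The forward--backward martingale decomposition of Lyons and Zheng~\cite{lz} was brought to Markov type in~\cite{npss}. Replacing $f$ by a smoother map is the idea behind metric Markov cotype~\cite{ball,mn}. The link between singular values of triangular products and last passage percolation is known for Brownian motion~\cite{bj,bbo}. We bound the oscillation of a martingale with online gradient descent~\cite{zink}, in the spirit of~\cite{rs}. The lower bounds use large girth as in~\cite{lmn}, F\o lner sets as in~\cite{anp}, the mod~2 homology covers of~\cite{ags}, and a net argument modelled on~\cite{jl}.

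\section{Background}
We collect the facts about matrices and symmetric spaces that we need; see~\cite{bhatia07,helgason} for details. We write $A\lesssim B$ if $A\le CB$ for a universal constant $C$, and $\norm{\cdot}_2$ for the $L^2$ norm of a random variable. Directly from~\eqref{eq:type}, $M_2$ is at least $1$ for a space with two points, is invariant under rescaling, and does not increase on passing to a subset. For a Riemannian product it equals the maximum over the factors.

\subsection{Positive definite matrices}
For real positive definite matrices $x,y\in\pd_n$, let $\lambda_1(x,y)\ge\dots\ge\lambda_n(x,y)$ be the logarithms of the eigenvalues of $x^{-1}y$. The Riemannian distance is
\[
 d(x,y)=\Bigl(\sum\nolimits_i\lambda_i(x,y)^2\Bigr)^{1/2}.
\]
The geodesics through $y$ are $s\mapsto y^{1/2}e^{sH}y^{1/2}$ with $H$ symmetric, and they have speed $\frob H$. An invertible matrix $g$ acts by $g\cdot x=gxg^T$, preserving all the $\lambda_i$. With base point $o=I$, the numbers $\lambda_i(o,g\cdot o)$ are twice the logarithms of the singular values of $g$. Hence, with $\wedge^k$ denoting the exterior power,
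\begin{equation}\label{eq:wedge}
 \sum\nolimits_{i\le k}\lambda_i(o,g\cdot o)=2\log\norm{\wedge^kg}_{\mathrm{op}} .
\end{equation}
Finally, $\pd_n$ is the Riemannian product of a line and $SL_n(\reals)/SO(n)$.

\subsection{Symmetric subspaces and triangular coordinates}\label{sec:coords}
Let $G\subseteq SL_n(\reals)$ be a connected noncompact semisimple group that is closed under transposition. Its orbit $\Mc=G\cdot o$ is a totally geodesic Hadamard submanifold of $\pd_n$, which we call a \emph{symmetric subspace}. Take an Iwasawa decomposition $G=KAN$ with $K\subseteq O(n)$ and $A$ consisting of symmetric matrices. Split $\reals^n$ into the weight spaces of $A$, called \emph{blocks}, and order them by decreasing weight. In an adapted orthonormal basis, $A$ is diagonal and the Lie algebra of $N$ is strictly block upper triangular.

Let $\mathcal I$ be the set of coordinates with nonzero weight. We call $q=|\mathcal I|$ the \emph{width} of $\Mc$. There are $m\le q+1$ blocks. Since $G=KAK$, at most $q$ of the numbers $\lambda_i(x,y)$ are nonzero when $x,y\in\Mc$.

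Every $x\in\Mc$ equals $B(x)B(x)^T$ for a unique $B(x)\in AN$, depending smoothly on $x$. Define $a(x)\in\reals^n$ by $B(x)_{ii}=e^{a_i(x)/2}$. The functions $a_i$ agree within each block and vanish for $i\notin\mathcal I$. Along a smooth curve $x(u)$ in $\Mc$ we have
\begin{equation}\label{eq:speed}
 B^{-1}\dot B=\tfrac12\diag(\dot a)+\nu,\qquad |\dot x|^2=|\dot a|^2+2\frob{\nu}^2 ,
\end{equation}
with $\nu$ strictly block upper triangular. The second identity holds because $B^{-1}\dot xB^{-T}=\diag(\dot a)+\nu+\nu^T$. In particular, $a:\Mc\to\reals^n$ is $1$-Lipschitz.

\section{Reversible chains in symmetric subspaces}
Throughout this section we fix a symmetric subspace $\Mc$ of width $q$, a stationary reversible chain $(Z_s)$ on $\Omega$, a map $f:\Omega\to\Mc$ and a time $t\ge1$. We discard states of probability zero and put
\[
 T:=t\,\E\, d\bigl(f(Z_0),f(Z_1)\bigr)^2 .
\]
Our goal is to show that the mean squared displacement at time $t$ is $\lesssim q\log(q+1)\,T$.

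\subsection{Smoothing}
We first replace $f$ by a nearby map under which the chain has almost no drift. For $y:\Omega\to\Mc$, write $Y_s=y(Z_s)$ and
\[
 v_s=\Exp_{Y_s}^{-1}(Y_{s+1}),\qquad \zeta_s=\E[v_s\mid Z_0,\dots,Z_s].
\]

\begin{lemma}[Small drift]\label{lem:smooth}
There is a map $y:\Omega\to\Mc$ such that, for every $s$,
\[
 \E\,d(Y_s,f(Z_s))^2\le T,\qquad t\,\E|v_s|^2\le T,\qquad t\,\bigl\||\zeta_s|\bigr\|_2\le\tfrac12\sqrt T .
\]
\end{lemma}
\begin{proof}
Let $y$ minimize the continuous and coercive function $\E\,d(Y_0,f(Z_0))^2+t\,\E\,d(Y_0,Y_1)^2$. Its value at $y=f$ is $T$, which gives the first two bounds. The gradient of $d(\cdot,x')^2$ at $x$ is $-2\Exp_x^{-1}(x')$. By reversibility, the first-order condition in the variables $y(z)$, $z\in\Omega$, therefore reads
\[
 \Exp_{Y_s}^{-1}(f(Z_s))+2t\,\zeta_s=0 .
\]
So the third bound follows from the first.
\end{proof}

We use this map $y$ for the rest of the section.

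\subsection{Small eigenvalues}
The Hessian of $d(x,\cdot)^2$ is unbounded, so we work with a truncation. For $R\ge1$ define
\[
 \varphi_R(u)=R\sqrt{R^2+u^2}-R^2,\qquad \Phi_R(x,x')=\sum\nolimits_i\varphi_R\bigl(\lambda_i(x,x')\bigr).
\]
Direct calculation gives $|\varphi_R'(u)|\le\min(R,|u|)$, $0<\varphi_R''\le1$ and $(\varphi_R')^2\le2\varphi_R$. Moreover, $u^2\le3\varphi_R(u)$ when $|u|\le R$.

\begin{lemma}[Curvature]\label{lem:curv}
Let $x,x'\in\Mc$, let $v\in T_{x'}\Mc$, and let $\nabla$ be the gradient of $\Phi_R(x,\cdot)$ at $x'$. Then $|\nabla|^2\le\min\{2\Phi_R(x,x'),\,d(x,x')^2\}$, and
\[
 \Phi_R\bigl(x,\Exp_{x'}(v)\bigr)\le\Phi_R(x,x')+\ip{\nabla}{v}+R|v|^2 .
\]
\end{lemma}
\begin{proof}
As $\Mc$ is totally geodesic, it suffices to work in $\pd_n$. By invariance we may take $x=I$ and $x'=\diag(y_i)$ with $y_i=e^{\lambda_i}$. Then $\Phi_R(I,\cdot)=\trace\psi(\cdot)$ for $\psi=\varphi_R\circ\log$. Abbreviate $\varphi_i'=\varphi_R'(\lambda_i)=y_i\psi'(y_i)$.

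Along the geodesic through $x'$ with direction $H$, the first derivative is $\sum_i\varphi_i'H_{ii}$. This gives the gradient bounds. By the Daleckii--Krein formula~\cite[Chapter V]{bhatia97}, the second derivative is
\[
 \sum_{i,j}H_{ij}^2\Bigl[\frac{\varphi_i'+\varphi_j'}2+y_iy_j\frac{\psi'(y_i)-\psi'(y_j)}{y_i-y_j}\Bigr]
 =\sum_{i,j}H_{ij}^2\,\frac{\varphi_i'-\varphi_j'}{2\tanh((\lambda_i-\lambda_j)/2)},
\]
where terms with $\lambda_i=\lambda_j$ are read as limits. Since $w\coth w\le1+|w|$, each coefficient is at most $\sup\varphi_R''+\sup|\varphi_R'|\le2R$. This bound holds at every point of the geodesic, and Taylor's theorem completes the proof.
\end{proof}

\begin{lemma}[Truncated displacement]\label{lem:small}
For every $R\ge1$ we have $\E\,\Phi_R(Y_0,Y_t)\le3RT$.
\end{lemma}
\begin{proof}
Put $m_s=\E\,\Phi_R(Y_0,Y_s)$ and $m^*=\max_{s\le t}m_s$. Apply Lemma~\ref{lem:curv} with $x=Y_0$, $x'=Y_s$ and $v=v_s$, and condition on $Z_0,\dots,Z_s$. By Cauchy--Schwarz,
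\[
 m_{s+1}\le m_s+\sqrt{2m_s}\,\bigl\||\zeta_s|\bigr\|_2+R\,\E|v_s|^2 .
\]
Summing and using Lemma~\ref{lem:smooth} gives $m^*\le\sqrt{m^*T/2}+RT\le m^*/2+T/4+RT$. Hence $m^*\le3RT$.
\end{proof}

The same inequality lets us replace the trajectory by a path whose length is controlled by $T$ alone. Set $\tau_0=0$, and let $\tau_{j+1}$ be the first time $s>\tau_j$ with $d(Y_{\tau_j},Y_s)\ge1$. Let $J$ be the largest index with $\tau_J\le t$, and put
\[
 \Theta=\sum\nolimits_{j<J}d(Y_{\tau_j},Y_{\tau_{j+1}})^2 .
\]

\begin{lemma}[Coarse path]\label{lem:coarse}
We have $\E\,\Theta\le126\,T$.
\end{lemma}
\begin{proof}
For $\tau_j\le s<\tau_{j+1}$, let $\nabla_s$ be the gradient of $\Phi_1(Y_{\tau_j},\cdot)$ at $Y_s$. It is determined by $Z_0,\dots,Z_s$, and $|\nabla_s|\le1$ by Lemma~\ref{lem:curv}. Put
\[
 S=\sum\nolimits_{s<t}\ip{\nabla_s}{v_s},\qquad Q=\sum\nolimits_{s<t}|v_s|^2 .
\]
Then $\E Q\le T$. The terms $\ip{\nabla_s}{v_s-\zeta_s}$ are martingale differences, so Lemma~\ref{lem:smooth} gives $\norm{S}_2\le\frac32\sqrt T$.

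The function $u\mapsto\sqrt{1+u}-1$ is subadditive, so $\Phi_1\ge\sqrt{1+d^2}-1$, which exceeds $2/5$ when $d\ge1$. Summing Lemma~\ref{lem:curv} over all $s<t$ therefore yields $\frac25J\le S+Q$. Thus either $J\le5Q$, or $J\le5S$ and then $J\le J^2\le25S^2$. It follows that $\E J\le62T$. Finally, $d(Y_{\tau_j},Y_{\tau_{j+1}})\le1+|v_{\tau_{j+1}-1}|$, so $\Theta\le2J+2Q$.
\end{proof}

\subsection{Large eigenvalues}
For a real function $h$ of a discrete or continuous time variable, define its \emph{$k$-oscillation}
\[
 V_k(h)=\sup\Bigl\{\sum\nolimits_{j=1}^k|h(u_j')-h(u_j)|\ :\ u_1\le u_1'\le u_2\le\dots\le u_k'\Bigr\}.
\]
This is a seminorm, and it is invariant under time reversal. The next lemma bounds the displacement of any path by the oscillations of its coordinates $a_i$. The length of the path enters only logarithmically.

\begin{lemma}[Eigenvalue sums]\label{lem:path}
Let $\gamma:[0,1]\to\Mc$ be piecewise smooth of length $\ell$, and let $1\le k\le q$. Then
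\[
 \sum_{i\le k}\lambda_i\bigl(\gamma(0),\gamma(1)\bigr)\le\sum_{i\in\mathcal I}V_k(a_i\circ\gamma)+2kq\log\bigl((q+1)^3(1+\ell)\bigr).
\]
\end{lemma}
\begin{proof}
Let $W(u)=\wedge^k\bigl(B(\gamma(0))^{-1}B(\gamma(u))\bigr)$. By~\eqref{eq:wedge}, the left side equals $2\log\norm{W(1)}_{\mathrm{op}}$. Let $\rho$ denote the action of matrices on $\wedge^k\reals^n$ by derivations, so that $\norm{\rho(X)}_{\mathrm{op}}\le k\norm X_{\mathrm{op}}$. By~\eqref{eq:speed},
\[
 \dot W=W\Bigl(\tfrac12\rho(\diag\dot a)+\sum\nolimits_{b<b'}\rho(\nu_{bb'})\Bigr),
\]
where $\nu_{bb'}$ is the part of $\nu$ with rows in block $b$ and columns in block $b'$. Note that
\begin{equation}\label{eq:nu}
 \int_0^1\sum\nolimits_{b<b'}\norm{\rho(\nu_{bb'})}_{\mathrm{op}}\,du\le km\int_0^1\frob{\nu}\,du\le km\ell .
\end{equation}

We let these operators act on row vectors. The space $\wedge^k\reals^n$ is the orthogonal sum of at most $m^k$ subspaces $E_\kappa$, where $\kappa_b$ counts the factors taken from block $b$. We view $\kappa$ as a configuration of $k$ particles on the blocks. On $E_\kappa$, the operator $\rho(\diag\dot a)$ is the scalar $\sum_b\kappa_b\dot a_{(b)}$, where $a_{(b)}$ is the common value of the $a_i$ on block $b$. The operator $\rho(\nu_{bb'})$ moves one particle from $b$ to $b'>b$. At most $k(m-1)$ such moves are possible in succession.

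Fix a unit vector $\xi\in E_\kappa$, and expand $\xi W(1)$ by Duhamel's formula in the operators $\rho(\nu_{bb'})$. The terms of order $j$ are indexed by $j$ moves and their ordered times, and they vanish for $j>k(m-1)$. Each term describes a trajectory $\kappa(u)$ of the particles. It is a product of $j$ operators $\rho(\nu_{bb'})$, applied to $\xi$, times the scalar
\[
 \exp\Bigl(\tfrac12\sum\nolimits_b\int_0^1\kappa_b(u)\,\dot a_{(b)}(u)\,du\Bigr).
\]
Each particle enters a given block at most once. So for every $l\ge1$, the set $\{u:\kappa_b(u)\ge l\}$ is a union of at most $k$ intervals. This set is empty if $l$ exceeds the dimension of block $b$. Writing $\kappa_b$ as the sum of the indicators of these sets, we see that the scalar is at most $e^{P/2}$, where $P=\sum_{i\in\mathcal I}V_k(a_i\circ\gamma)$. Using~\eqref{eq:nu} and summing over $\kappa$, we get
\[
 \norm{W(1)}_{\mathrm{op}}\le m^ke^{P/2}\sum_{j\le k(m-1)}\frac{(km\ell)^j}{j!}\le m^ke^{P/2}(1+km\ell)^{k(m-1)} .
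\]
The claim follows because $k\le q$ and $m\le q+1$.
\end{proof}

It remains to bound the oscillation of a scalar function along the chain.

\begin{lemma}[Oscillation]\label{lem:osc}
For $h:\Omega\to\reals$, let $e=\E(h(Z_1)-h(Z_0))^2$. Then for every $k\ge1$,
\[
 \bigl\|V_k\bigl((h(Z_s))_{0\le s\le t}\bigr)\bigr\|_2\le10\sqrt{kte}.
\]
\end{lemma}
\begin{proof}
We begin with a deterministic inequality. Consider a real sequence with increments $\xi_0,\dots,\xi_{t-1}$. Its $k$-oscillation equals $\sum_sc_s\xi_s$ for some $c_s\in\{-1,0,1\}$ with $\sum_s|c_{s+1}-c_s|\le2k$, where we set $c_t=c_{t-1}$. Let $\Sigma_s=(\xi_0^2+\dots+\xi_s^2)^{1/2}$ and $\Sigma=\Sigma_{t-1}$, and ignore the initial indices with $\Sigma_s=0$. Put $\eta_s=\sqrt k/\Sigma_s$. Starting from $0$, let $\theta_{s+1}$ be the point of $[-1,1]$ nearest to $\theta_s+\eta_s\xi_s$. With $A_s=(\theta_s-c_s)^2\in[0,4]$, we obtain
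\[
 (c_s-\theta_s)\xi_s\le\frac{A_s-(\theta_{s+1}-c_s)^2}{2\eta_s}+\frac{\eta_s\xi_s^2}2
 \le\frac{A_s-A_{s+1}+4|c_{s+1}-c_s|}{2\eta_s}+\frac{\eta_s\xi_s^2}2 .
\]
The sequence $1/\eta_s$ is nondecreasing, and $\sum_s\xi_s^2/\Sigma_s\le2\Sigma$. Summation by parts gives
\[
 V_k\le\sum\nolimits_s\theta_s\xi_s+\frac{(2+4k)\Sigma}{\sqrt k}+\sqrt k\,\Sigma\le\sum\nolimits_s\theta_s\xi_s+7\sqrt k\,\Sigma .
\]
Here $\theta_s$ depends only on $\xi_0,\dots,\xi_{s-1}$. Hence every martingale satisfies $\norm{V_k}_2\le8\sqrt k\,\norm\Sigma_2$.

Now let $\beta(z)=\E[h(Z_1)-h(Z_0)\mid Z_0=z]$, and set
\[
 \xi_s=h(Z_{s+1})-h(Z_s)-\beta(Z_s),\qquad \xi_s'=h(Z_s)-h(Z_{s+1})-\beta(Z_{s+1}).
\]
The $\xi_s$ are martingale differences. By reversibility, so are the $\xi_s'$ in reversed time. Both have second moments at most $e$. The sequence $(h+\beta/2)(Z_s)$ has increments $(\xi_s-\xi_s')/2$, so its $k$-oscillation has $L^2$ norm at most $8\sqrt{kte}$.

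Lastly, Cauchy--Schwarz gives $V_k(\beta(Z))\le2\sqrt k\,(\sum_{s\le t}\beta(Z_s)^2)^{1/2}$, and $\E\beta(Z_s)^2\le e$. So the term $\beta/2$ contributes at most $\sqrt{2kte}$.
\end{proof}

\subsection{Diffusive rate}
We can now combine the two regimes.

\begin{theorem}[Upper bound]\label{thm:upper}
Every symmetric subspace $\Mc$ of width $q$ satisfies $M_2(\Mc)\lesssim\sqrt{q\log(q+1)}$.
\end{theorem}
\begin{proof}
Let $\gamma$ be the broken geodesic through $Y_{\tau_0},\dots,Y_{\tau_J},Y_t$, with piece lengths $D_j$. The last piece is shorter than $1$ and the others have length at least $1$. Hence $\sum_jD_j$ and $\sum_jD_j^2$ are both at most $\Theta+1$.

Let $\ell_{ij}$ be the total variation of $a_i$ on piece $j$. By~\eqref{eq:speed} and Minkowski's inequality, $\sum_i\ell_{ij}^2\le D_j^2$. Given $k$ nonoverlapping time intervals, cut each at the first and last vertex time of $\gamma$ that it contains. This leaves at most $k$ intervals with endpoints at vertices, together with nonoverlapping remainders lying in at most $2k$ pieces. Writing $a_i(Y)=(a_i(Y_s))_{0\le s\le t}$, we conclude that
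\[
 V_k(a_i\circ\gamma)\le V_k(a_i(Y))+\Bigl(2k\sum\nolimits_j\ell_{ij}^2\Bigr)^{1/2}.
\]
Summed over $i\in\mathcal I$, the last term is at most $\sqrt{2kq(\Theta+1)}$. For $1\le k\le q$ define
\[
 U_k=\frac1k\Bigl(\sum\nolimits_{i\in\mathcal I}V_k(a_i(Y))+\sqrt{2kq\Theta}\Bigr).
\]
The numbers $e_i=\E(a_i(Y_1)-a_i(Y_0))^2$ satisfy $t\sum_ie_i\le T$, because $a$ is $1$-Lipschitz. Lemmas~\ref{lem:coarse} and~\ref{lem:osc}, with Cauchy--Schwarz over $i\in\mathcal I$, therefore give
\begin{equation}\label{eq:U}
 \norm{U_k}_2\le26\sqrt{qT/k}.
\end{equation}

Write $\lambda_i=\lambda_i(Y_0,Y_t)$. Apply Lemma~\ref{lem:path} to $\gamma$ and to its reversal, and divide by $k$. This yields
\[
 \max\{\lambda_k,\,-\lambda_{n+1-k}\}\le U_k+\sqrt{2q}+2q\log\bigl((q+1)^3(2+\Theta)\bigr).
\]
We have $2+\Theta\le(q+1)^3(1+\Theta/q^3)$ and $\log(1+u)\le\sqrt u$. With $R=30q\log(q+1)$, it follows that
\[
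 \max\{\lambda_k,\,-\lambda_{n+1-k}\}\le U_k+2\sqrt{\Theta/q}+R/2 .
\]
At most $q$ of the $\lambda_i$ are nonzero. So each $\lambda_i$ with $|\lambda_i|>R$ satisfies $\lambda_i^2\le8U_k^2+32\Theta/q$ for some $k\le q$, and each $k$ is used at most twice. The remaining ones satisfy $\lambda_i^2\le3\varphi_R(\lambda_i)$. Altogether,
\[
 d(Y_0,Y_t)^2\le3\Phi_R(Y_0,Y_t)+16\sum\nolimits_{k\le q}U_k^2+32\,\Theta .
\]
By~\eqref{eq:U} and Lemmas~\ref{lem:small} and~\ref{lem:coarse}, the right side has expectation $\lesssim q\log(q+1)\,T$. Finally, Lemma~\ref{lem:smooth} gives
\[
 \norm{d(f(Z_0),f(Z_t))}_2\le\norm{d(Y_0,Y_t)}_2+2\sqrt T .\qedhere
\]
\end{proof}

\section{Specializing to positive definite matrices}\label{sec:pd}
The space $SL_n(\reals)/SO(n)$ has width $n$, so Theorem~\ref{thm:upper} gives $M_2(\pd_n)\lesssim\sqrt{n\log(n+1)}$. We now show that the exponent $1/2$ is correct. Throughout, $n\ge4$ and $g=\lfloor n/2\rfloor$.

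\subsection{A solvable group that imitates the free group}
Let $\varepsilon_i=(-1)^{i+1}$. Let $u$ be the $n\times n$ matrix with ones on the diagonal and the first superdiagonal, and zeros elsewhere. For $L>0$ set
\[
 \alpha=\diag\bigl(e^{L\varepsilon_i/2}\bigr),\qquad \beta=u\alpha u^{-1},\qquad \Delta=L\sqrt n+2d(o,u\cdot o).
\]
Each of $\alpha^{\pm1},\beta^{\pm1}$ moves $o$ by at most $\Delta$.

\begin{lemma}[Free ball]\label{lem:free}
If $L$ is large enough, then every reduced word $w$ in $\alpha^{\pm1},\beta^{\pm1}$ of length $\ell\le g$ satisfies $d(o,w\cdot o)\ge\ell\Delta/3$.
\end{lemma}
\begin{proof}
Assume $\ell\ge1$. Write the $s$-th letter as $b_s\alpha^{\eta_s}b_s^{-1}$ with $b_s\in\{I,u\}$ and $\eta_s=\pm1$. Then $w=b_1Wb_\ell^{-1}$, where
\[
 W=\alpha^{\eta_1}u_1\alpha^{\eta_2}\cdots u_{\ell-1}\alpha^{\eta_\ell},\qquad u_s=b_s^{-1}b_{s+1}.
\]
Since $w$ is reduced, $u_s=u^{\pm1}$ whenever $\eta_s\ne\eta_{s+1}$. Let $c\le\ell-1$ be the number of these sign changes, and let $k=\lfloor n/4\rfloor$. Let $S_1$ consist of the first $k$ indices $i$ with $\varepsilon_i=\eta_1$, and let $S_\ell=S_1+c$. This set lies in $\{1,\dots,n\}$ because $2k+g\le n$.

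Denote minors by $W[S,S']$. A minor of an upper triangular matrix vanishes unless $S\le S'$, where sorted $k$-sets are compared entry by entry. The Cauchy--Binet formula thus gives
\[
 W[S_1,S_\ell]=\sum_{S_1\le S_2\le\dots\le S_\ell}\ \prod_{s<\ell}u_s[S_s,S_{s+1}]\ \exp\Bigl(\frac L2\sum_{s\le\ell}\sum_{i\in S_s}\eta_s\varepsilon_i\Bigr),
\]
with the endpoints $S_1,S_\ell$ fixed. The exponent is at most $Lk\ell/2$, with equality exactly when $\varepsilon_i=\eta_s$ for all $s$ and all $i\in S_s$. In that case every entry increases at each sign change. Its total increase is $c$, so it increases by exactly $1$ at each sign change and is constant otherwise. Hence there is exactly one maximizing chain.

The coefficient of this chain is $\pm1$. Indeed, $u_s[S,S]=1$. If the elements of $S$ are spaced by $2$, then the submatrix of $u^{\pm1}$ with rows $S$ and columns $S+1$ is triangular with diagonal entries $\pm1$. All coefficients in the sum are independent of $L$, so $|W[S_1,S_\ell]|\ge\frac12e^{Lk\ell/2}$ for large $L$. By~\eqref{eq:wedge} and Cauchy--Schwarz,
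\[
 d(o,w\cdot o)\ge d(o,W\cdot o)-2d(o,u\cdot o)\ge L\ell\sqrt k-2-2d(o,u\cdot o).
\]
Since $\sqrt{k/n}\ge1/\sqrt7>1/3$ and there are finitely many words, the claim holds for large $L$.
\end{proof}

\subsection{A finite chain with linear speed}\label{sec:chain}
Fix $L$ as in Lemma~\ref{lem:free}, and let $\Gamma$ be the group generated by $\alpha$ and $\beta$. Its Cayley graph, with edges $\{x,x\alpha\}$ and $\{x,x\beta\}$, is $4$-regular and has girth greater than $g$.

The group $\Gamma$ consists of upper triangular matrices, so it is solvable and hence amenable. By F\o lner's criterion, there is a finite set $F\subset\Gamma$ that contains the ball of radius $g$ around at least half of its points. Passing to a suitable component, we may assume that $F$ induces a connected subgraph.

Let $(X_s)$ be the following chain on $F$. It starts from the uniform distribution, picks one of the four incident edges at random, and crosses that edge unless it leaves $F$. This chain is stationary and reversible. With probability at least $1/2$, its starting point is one from which the first $g$ steps form a simple random walk. For such a starting point and $t\le g$, the reduced word traced by time $t$ has expected length at least $t/2$.

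\begin{theorem}[Lower bound]\label{thm:lower}
For $n\ge4$ and $p\ge1$ we have $M_p(\pd_n)\ge\frac1{12}\lfloor n/2\rfloor^{1-1/p}$.
\end{theorem}
\begin{proof}
Take $f(x)=x\cdot o$. Each step of $f(X_s)$ has length at most $\Delta$. By Lemma~\ref{lem:free} and Jensen's inequality,
\[
 \E\,d(f(X_0),f(X_g))^p\ge\tfrac12(g\Delta/6)^p .
\]
Substituting into~\eqref{eq:type} with $t=g$ proves the claim.
\end{proof}

\begin{rmk}[Infinite dimensions]
Consider the positive invertible operators on $\ell_2$ that differ from the identity by a Hilbert--Schmidt operator, with the same formula for the distance. This nonpositively curved symmetric space contains every $\pd_n$ isometrically. By Theorem~\ref{thm:lower}, it does not have Markov type $p$ for any $p>1$.
\end{rmk}

\section{General symmetric spaces}
To pass from width to rank, we use Cartan's classification~\cite[Chapter X]{helgason}. Apart from finitely many exceptional spaces, an irreducible symmetric space of noncompact type and rank $r$ is the symmetric space of a group $G$ of one of two kinds:
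\begin{enumerate}
\item $SL_{r+1}(\mathbb F)$, where $\mathbb F$ is $\reals$, $\mathbb C$ or $\mathbb H$;
\item the identity component of the special isometry group of a nondegenerate symmetric, alternating, Hermitian or skew-Hermitian form over such an $\mathbb F$, of Witt index $r$.
\end{enumerate}
We also use two theorems of Mostow~\cite{mostow1,mostow2}. First, a connected semisimple matrix group is closed under transposition for a suitable inner product. Second, a connected semisimple subgroup of $G$ has a totally geodesic orbit in the symmetric space of $G$, and this orbit is a symmetric space of the subgroup.

\begin{theorem}[Rank]\label{thm:rank}
Let $\Mc$ be a symmetric space of noncompact type, and let $r$ be the largest rank of its irreducible factors. Then
\[
 \sqrt r\ \lesssim\ M_2(\Mc)\ \lesssim\ \sqrt{r\log(r+1)} .
\]
\end{theorem}
\begin{proof}
By the product rule for $M_2$, we may assume that $\Mc$ is irreducible. Its metric is then unique up to scale. Each exceptional space is a rescaled symmetric subspace through the adjoint representation. It has finite $M_2\ge1$ by Theorem~\ref{thm:upper}, so these finitely many spaces affect only the constants.

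For the other spaces, regard the defining representation of $G$ as a real representation. In the first case it has $r+1$ weights. In the second case it has $2r$ nonzero weights, carried by a basis $e_1,\dots,e_r$ of a maximal isotropic subspace and a dual isotropic basis $e_1',\dots,e_r'$. Each nonzero weight space has dimension one over $\mathbb F$. So $\Mc$ is a rescaled symmetric subspace of width at most $8r$, and Theorem~\ref{thm:upper} gives the upper bound.

For the lower bound we may assume $r\ge4$. The group $G$ contains $SL_r(\reals)$. In the second case, this subgroup acts in the standard way on the $e_i$, contragrediently on the $e_i'$, and trivially on their orthogonal complement. Hence $\Mc$ contains a rescaled copy of $SL_r(\reals)/SO(r)$. That space has the same constant $M_2$ as $\pd_r$, so Theorem~\ref{thm:lower} applies.
\end{proof}

\section{Application to Lipschitz extension}
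For metric spaces $\Mc$ and $\Yc$, let $e(\Mc,\Yc)$ be the infimum of those $K$ such that every $1$-Lipschitz map from a subset of $\Mc$ to $\Yc$ has a $K$-Lipschitz extension to $\Mc$. Kirszbraun's theorem says that $e(\ell_2,\ell_2)=1$.

\subsection{Extension with a loss that depends only on the rank}
Generalizing Ball's theorem, Mendel and Naor~\cite[Corollary 1.13]{mn} proved that $e(\Mc,\Yc)\lesssim M_2(\Mc)$ for every metric space $\Mc$ and every complete CAT(0) space $\Yc$. Theorem~\ref{thm:rank} therefore has the following consequence.

\begin{theorem}[Extension]\label{thm:ext}
Let $\Mc$ and $r$ be as in Theorem~\ref{thm:rank}, and let $\Yc$ be a complete CAT(0) space. Then $e(\Mc,\Yc)\lesssim\sqrt{r\log(r+1)}$.
\end{theorem}

\subsection{No dimension-free Kirszbraun theorem}
A large Markov type constant does not by itself obstruct extension. To obtain an obstruction, we lift the chain of Section~\ref{sec:chain} to a cover.

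\begin{theorem}[Failure of uniform extension]\label{thm:noext}
We have $e(\pd_N,\ell_2)\to\infty$ as $N\to\infty$.
\end{theorem}
\begin{proof}
Since $\pd_N$ embeds isometrically in $\pd_{N+1}$, it suffices to show that the sequence is unbounded. Take $n,g,\Delta,F$ as in Section~\ref{sec:pd}. Let $\mathcal E$ be the edge set of the graph induced on $F$, and fix $x_0\in F$.

Let $\Omega$ consist of the sets $\sigma\subseteq\mathcal E$ whose set of odd-degree vertices is $\{x_0\}\triangle\{x\}$ for some $x=x(\sigma)\in F$. Because $F$ is connected, every $x$ arises from the same number of sets $\sigma$. Lift $(X_s)$ to a chain $(Z_s)$ on $\Omega$ by toggling each edge as it is crossed. The lifted chain is reversible for the uniform distribution. Put $h(\sigma,\sigma')=|\sigma\triangle\sigma'|$ and
\[
 \Psi(\sigma)=\bigl(x(\sigma)\cdot o\bigr)\oplus\exp\bigl(\Delta\diag(\mathbf 1_\sigma)\bigr)\in\pd_{n+|\mathcal E|}.
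\]
Writing $h=h(\sigma,\sigma')$ and $\delta=d(\Psi(\sigma),\Psi(\sigma'))$, we have
\[
 \delta^2=d\bigl(x(\sigma)\cdot o,\,x(\sigma')\cdot o\bigr)^2+\Delta^2h .
\]
The set $\sigma\triangle\sigma'$ contains a path from $x(\sigma)$ to $x(\sigma')$. If $h\le g$, it contains no cycle and has at most two odd vertices, so it equals that path. With Lemma~\ref{lem:free}, this gives
\begin{equation}\label{eq:Psi}
 \Delta\sqrt h\le\delta\le\sqrt2\,\Delta h\quad\text{always},\qquad\quad \delta\ge\Delta h/3\quad\text{if }h\le g .
\end{equation}

Let $D=\lfloor g^{1/3}\rfloor$. The Gaussian kernel is positive definite on $\{0,1\}^{\mathcal E}\subset\reals^{\mathcal E}$, so there is a map $\psi:\Omega\to\ell_2$ with
\[
 \norm{\psi(\sigma)-\psi(\sigma')}^2=D^3\bigl(1-e^{-h/D^2}\bigr)\le\min\{Dh,\,D^3\}.
\]
Choose a maximal set $\mathcal N\subseteq\Omega$ whose distinct elements satisfy $h\ge D$. Define $f(\Psi(\sigma))=\Delta\psi(\sigma)$ for $\sigma\in\mathcal N$. This map is $3$-Lipschitz. Indeed, by~\eqref{eq:Psi}, we have $\Delta\sqrt{Dh}\le\Delta h\le3\delta$ when $D\le h\le g$, and $\Delta D^{3/2}\le\Delta\sqrt h\le\delta$ when $h>g$.

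Let $\tilde f$ be a $K$-Lipschitz extension of $f$. Every $\sigma\in\Omega$ is within $h$-distance $D$ of $\mathcal N$, so
\[
 \norm{\tilde f(\Psi(\sigma))-\Delta\psi(\sigma)}\le(\sqrt2K+1)\Delta D .
\]
Take $t=D^2\le g$. Since $M_2(\ell_2)=1$, the vector $\tilde f(\Psi(Z_t))-\tilde f(\Psi(Z_0))$ has root mean square norm at most $\sqrt2K\Delta D$.

On the other hand, a walk of at most $g$ steps traces no cycle, so $h(Z_0,Z_t)$ is the length of its reduced word. By Section~\ref{sec:chain}, this length has expectation at least $t/4$. As $1-e^{-u}\ge u/2$ on $[0,1]$, we get $\E\norm{\psi(Z_t)-\psi(Z_0)}^2\ge D^3/8$. The triangle inequality in $L^2$ now yields
\[
 \sqrt{D/8}\le3\sqrt2\,K+2 .
\]
Letting $n\to\infty$ makes $D$, and hence $K$, arbitrarily large.
\end{proof}

\section{Discussion}
We showed that the Markov type~2 constant of a symmetric space of noncompact type is $r^{1/2+o(1)}$, where $r$ is the largest rank of an irreducible factor. So the universal bound for compact symmetric spaces has no noncompact counterpart, yet the dimension plays no role once the rank is fixed. For instance, the spaces $SO(r,m)/S(O(r)\times O(m))$ obey a single bound for all $m\ge r$.

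Two gaps remain. First, we have not removed the factor $\sqrt{\log(r+1)}$ from the upper bound. It enters twice in the proof of Theorem~\ref{thm:upper}: through the truncation level $R$, and through summing the squares of~\eqref{eq:U}. We expect that $\sqrt r$ is the true order. Second, Theorem~\ref{thm:noext} gives no useful rate, because the cover lives in matrices much larger than $n\times n$. Whether $e(\pd_n,\ell_2)$ grows like a power of $n$ is left open.

\end{document}
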